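\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\FIXP}{\mathrm{FIXP}}
\newcommand{\PPAD}{\mathrm{PPAD}}
\newcommand{\Gc}{\mathcal C}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\clip}{\operatorname{clip}}

\title{FIXP-Completeness in Two-Player Stochastic Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Discounted stochastic games are a basic model of strategic interaction over time. Computing an exact stationary equilibrium is known to lie in $\FIXP$, but the matching hardness result is inherited from normal-form games and needs three players. We determine the complexity for two players, for all fixed rational discount factors:
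\begin{itemize}
\item computing an exact stationary Nash, correlated, or coarse correlated equilibrium is $\FIXP$-complete, even with two actions per player and deterministic transitions;
\item in switching-control games a rational equilibrium always exists and finding one is $\PPAD$-complete, whereas admitting any one transition form that depends on both players makes the problem $\FIXP$-complete;
\item $\FIXP$-completeness persists for zero-sum rewards whenever the players' discount factors differ.
\end{itemize}
The second result extends Filar's orderfield theorem (1981) from zero-sum to general-sum discounted games.

The hardness proofs use a state at which the players play matching pennies. If both players influence the transition there, the payoff at that state is a quadratic or reciprocal function of the payoff at the next one. Either function, together with a turn-based feedback gate, simulates all algebraic circuits.
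\end{abstract}

\tableofcontents

\section{Introduction}
How many players does it take to make an equilibrium as hard to compute as an arbitrary algebraic fixed point? For games in normal form the answer is three. A two-player game with rational payoffs has a rational Nash equilibrium, and finding one is $\PPAD$-complete~\cite{CDT09}. With a third player all equilibria may be irrational, and exact computation is complete for $\FIXP$, the class of Brouwer problems given by algebraic circuits~\cite{EY10}.

A \emph{stochastic game}~\cite{Sha53} adds a state. In each round the players choose actions simultaneously and collect rewards, and the state moves according to a distribution determined by their actions. If rewards are discounted, there is a Nash equilibrium in \emph{stationary} strategies, which depend only on the current state~\cite{Fin64,Tak64}. Filos-Ratsikas, Hansen, H\o gh, and Hollender~\cite[Theorem~4.4]{FRHH23} prove that computing one is $\FIXP$-complete. Their hard instances are normal-form games, viewed as games with one state, and so have at least three players.

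For two players the known results point in both directions. Equilibria can be irrational, and exact computation is hard for the square-root-sum problem~\cite{EY10} and for PosSLP, the problem of testing the sign of an arithmetic circuit~\cite{AC26,SP26}. On the other hand, Hansen and Nie~\cite{HN25} show that the problem is in $\PPAD$ if every state is \emph{turn-based}, meaning that at most one player has a choice there. This leaves the following question.
\begin{quote}\itshape
Which classes of two-player stochastic games have rational equilibria, and are the other classes as hard as all of $\FIXP$?
\end{quote}

We give a complete answer for classes that contain the turn-based games and are defined by the transitions allowed at a single state. A \emph{transition form} is a table that assigns to each pair of actions a rational distribution over a list of slots. A state has this form if its transitions arise by placing a state in each slot. The form is \emph{jointly controlled} if the distribution depends on the actions of both players.

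\begin{theorem}[see Theorems~\ref{thm:joint} and~\ref{thm:switching}]\label{thm:dichotomy}
Fix rational discount factors in $(0,1)$ and a set $\mathcal T$ of transition forms. Consider the rational two-player games in which each state is turn-based or has a form in $\mathcal T$.
\begin{enumerate}
\item If no form in $\mathcal T$ is jointly controlled, then each game has a rational stationary Nash equilibrium, and finding one is $\PPAD$-complete.
\item Otherwise some game has no rational stationary Nash equilibrium, and finding an exact stationary Nash equilibrium is $\FIXP$-complete.
\end{enumerate}
\end{theorem}

\subsection{Nash and Correlated Equilibria}
Correlation usually makes equilibria easier to compute. In a normal-form game the correlated and the coarse correlated equilibria form rational polytopes. In stochastic games, approximate stationary coarse correlated equilibria are $\PPAD$-hard to find~\cite{DGZ23,FKPP26}. We show that correlation does not remove the algebraic difficulty either, and that the difficulty does not depend on random transitions.

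\begin{theorem}[Informal]
For two players, computing an exact stationary Nash, correlated, or coarse correlated equilibrium is $\FIXP$-complete, even if transitions are deterministic and each player has at most two actions per state.
\end{theorem}
Theorem~\ref{thm:joint} is the precise statement. For the same games, deciding whether some stationary Nash equilibrium gives player~1 at least a prescribed payoff is complete for the existential theory of the reals (Corollary~\ref{cor:etr}).

\subsection{Switching Control}
In a \emph{switching-control} game, the transition at each state depends on the action of only one player, who may vary with the state. Both players may still have many actions everywhere, and the rewards are arbitrary. A class of games has the \emph{orderfield property} if each game in it has a stationary equilibrium in the field generated by its data.

Filar~\cite{Fil81} proves this property for zero-sum switching-control games. For general-sum games it is known for subclasses, notably when the same player controls every state~\cite{PR81} and when every state is turn-based~\cite{HN25}. For discounted payoffs, the next theorem contains all three existence results.

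\begin{theorem}[Informal]
Two-player general-sum discounted switching-control games have the orderfield property, and computing an exact stationary Nash equilibrium in them is $\PPAD$-complete.
\end{theorem}
We prove this in Section~\ref{sec:switching} as Theorem~\ref{thm:switching}.

\subsection{Zero-Sum Rewards}
In their discussion of Shapley's zero-sum games, Filos-Ratsikas et al.~\cite[Section~1.2]{FRHH23} record $\FIXP$-completeness for two players as open. We make no hardness claim for zero-sum games with a common discount factor, whose threshold problem Suilen and P\'erez~\cite{SP26} show to be PosSLP-complete. Any fixed difference in patience, however, gives $\FIXP$-hardness.

\begin{theorem}[Informal]
For all fixed rational discount factors $\gamma_1\ne\gamma_2$ of the two players, computing an exact stationary equilibrium is $\FIXP$-complete even if the rewards sum to zero in every round.
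\end{theorem}
See Theorem~\ref{thm:zero} in Section~\ref{sec:zero}.

\subsection{Background and Related Work}
\paragraph{PPAD, FIXP, and Stationary Equilibria}
Approximate stationary Nash equilibria can be found in $\PPAD$~\cite{DLMWY23,JMS23}. Finding them is $\PPAD$-hard in turn-based games~\cite{JMS23}, already with two players~\cite{DGZ23}. Hansen and Nie~\cite{HN25} simplify the two-player reduction. For turn-based games they also prove irrationality with three players and square-root-sum hardness with four. Payoff constraints in multi-player turn-based games are studied by Hansen and S\o lvsten~\cite{HS20}.

Our reduction starts from the $\FIXP$-complete circuit problem of Filos-Ratsikas, Giannakopoulos, Hollender, Lazos, and Po\c{c}as~\cite{FGHLP23}. It uses two simulation lemmas of Shimizu~\cite{Shi26}. One builds affine gates from $\min\{1,2-u-v\}$, and the other obtains squaring from a reciprocal by a variant of Hua's identity~\cite{Hua49}.

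\paragraph{The Orderfield Property}
The book of Filar and Vrieze~\cite{FV97} treats the classical structured classes. These include games with additive rewards and transitions, whose zero-sum version has the orderfield property~\cite{RTV85}. Krishnamurthy, Parthasarathy, and Ravindran~\cite{KPR12} survey the general-sum results and prove the property for a subclass of switching-control games. Thuijsman and Raghavan~\cite{TR97} study general-sum switching-control games under a different criterion, namely limiting-average $\varepsilon$-equilibria that need not be stationary.

\paragraph{Zero-Sum Games}
Simultaneous moves are the source of arithmetic in the hardness results of~\cite{EY10,AC26,SP26} for zero-sum games. The discounted value is the unique fixed point of a monotone contraction, and it can be approximated in polynomial time~\cite{ACI26}. A proof of $\FIXP$-hardness must combine such arithmetic with arbitrary cyclic feedback, and must do so without error.

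\section{Proof Overview}
\subsection{The Challenge of Two Players}
Fix the supports of a stationary profile. The equilibrium conditions then split into two unrelated systems. One involves the payoffs of player~1 and the strategy of player~2, and the other involves the payoffs of player~2 and the strategy of player~1. Thus no exact real number can be passed from one system to the other. We store every circuit variable as a payoff of player~1, and we use the incentives of player~2 only through their signs.

\subsection{A Reciprocal from Matching Pennies}
Let the players choose $a,b\in\{0,1\}$, and let player~2 pay $(a-\frac12)(b-\frac12)$ to player~1. Suppose that play continues only if $a=b=1$, and that the continuation is worth a small amount $t\ge0$ to player~1. If the continuation is also of small value to player~2, then both players must mix. Player~1 is indifferent exactly when $b=1$ has probability $1/(2(1+t))$, and his payoff is then
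\[
 \frac14\Bigl(1-\frac1{1+t}\Bigr).
\]
The exact continuation value of player~2 does not appear. For a general jointly controlled form, the same argument gives $\pi t-\alpha\beta t^2/(1+\sigma t)$ with $\alpha\beta\ne0$. Up to affine terms, this is a square if $\sigma=0$ and a reciprocal otherwise.

\subsection{An Exact Feedback Gate}
To enforce $z=\min\{1,2-u-v\}$, we let player~2 decide whether player~1 receives a unit reward. The resulting payoff of player~1 is $z$. After receiving the reward, player~1 may run a test that earns him a positive multiple of $z+u+v-2$ and hurts player~2. She prefers to grant the reward if he never tests, and to withhold it if he always does. This is the usual pairing of an output player with a comparing player~\cite{DGP09}, adapted to turn-based games in~\cite{JMS23,DGZ23}. Our version is exact because the test has value zero whenever it is reached, so it never disturbs $z$.

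\subsection{Linearity under Switching Control}
Suppose that player~2 alone controls the transition at a state. Her mixed action $y$ there is multiplied by the unknown payoffs $v$ of player~1. But the best responses of player~1 at this state do not depend on $v$, so they confine $y$ to a fixed polytope. Only one bilinear equation remains. It is solvable in $y$ exactly when its left side lies between the values at two vertices of the polytope, and this condition is linear in $v$. Hansen and Nie~\cite{HN25} use this interval argument for turn-based games, where the vertices are pure actions.

\section{Preliminaries}
We write $\Delta(X)$ for the distributions on a finite set $X$, and $\clip(t)=\min\{1,\max\{0,t\}\}$. Functions of actions are extended multilinearly to mixed actions. A mixed action on $\{0,1\}$ is identified with the probability of $1$. Rational inputs are written in binary.

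\subsection{Fixed Points and Circuits}
An \emph{SL-reduction} between real search problems maps instances in polynomial time. From any solution of the image it recovers a solution of the original instance, each coordinate being a rational affine function of one coordinate. These functions must be computable in polynomial time. A problem is in $\FIXP$ if it SL-reduces to finding a fixed point of a self-map of a rational polytope, given by a circuit over $+,-,\times,\div,\min,\max$ and rational constants that never divides by zero~\cite{EY10}. Completeness for $\FIXP$ refers to SL-reductions.

Let $\mathcal F$ be a set of continuous \emph{gates} $[0,1]^d\to[0,1]$ with $d\le2$. An \emph{$\mathcal F$-circuit} has variables $z_1,\dots,z_N\in[0,1]$ and, for each $k$, one equation setting $z_k$ equal to a gate of $\mathcal F$ applied to some of the variables. Cycles and repeated indices are allowed. A \emph{solution} satisfies all equations. An \emph{affine gate} is a map $\clip(c_0+c_1u+c_2v)$ with rational coefficients.

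\begin{lemma}[{\cite[Propositions~5.5 and~5.6]{FGHLP23}}]\label{lem:source}
Solving a circuit with gates $1-u$, $\clip(u+v)$, and $u^2$ is $\FIXP$-complete. With only the first two gates, satisfying all equations within a certain constant error is $\PPAD$-complete.
\end{lemma}

We say that $\mathcal F$ \emph{simulates} a gate $f$ if some finite system of $\mathcal F$-gates, defining an output and auxiliary variables, has the following property: for all fixed inputs, the output equals the value of $f$ in every solution. Such a system has a solution for all inputs by Brouwer's theorem. Hence, if each $f$-gate of a circuit is replaced by a fresh copy of the system, the new solution set projects onto the old one. Put
\[
 H(u,v)=\min\{1,2-u-v\},\qquad R_\tau(u)=\frac1{1+\tau u}.
\]

\begin{lemma}[{\cite[Lemmas~4.6 and~4.1]{Shi26}}]\label{lem:simulate}
The constant $1$ and $H$ simulate every affine gate. For each rational $\tau>0$, affine gates and $R_\tau$ simulate $u^2$.
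\end{lemma}
We recall the constructions. We have $1-u=H(1,u)$ and $\clip(u+v)=H(1-u,1-v)$, which give clipped differences and clipped integer multiples. For an integer $n\ge2$, the only solution of $w=\clip(u-\clip((n-1)w))$ is $w=u/n$. A general affine gate is obtained by scaling down, summing the positive and the negative terms separately, subtracting, and scaling up. For squaring,
\[
 w=\frac{2+\tau}{4\tau}\Bigl(R_\tau\bigl(\tfrac{1+u}2\bigr)+R_\tau\bigl(\tfrac{1-u}2\bigr)\Bigr)-\frac1\tau
 =\frac{\tau u^2}{(2+\tau)^2-\tau^2u^2}
\]
lies in $[0,1]$, and $u^2=(2+\tau)^2\tau^{-2}(1-R_\tau(w))$.

\subsection{Stochastic Games}
A \emph{game} has a finite state set $S$, finite action sets $A_s$ and $B_s$ for players~1 and~2, rewards $r_i(s,a,b)$, transitions $P(\cdot\mid s,a,b)\in\Delta(S)$, and discount factors $\gamma_1,\gamma_2\in(0,1)$. The usual model has $\gamma_1=\gamma_2$. For $v\in\R^S$ let
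\[
 Q_i^v(s,a,b)=r_i(s,a,b)+\gamma_i\sum_{s'}P(s'\mid s,a,b)\,v(s').
\]
A \emph{policy} $\mu$ specifies $\mu_s\in\Delta(A_s\times B_s)$ for each state, with marginals $x_s$ and $y_s$. Let $V_i(s)$ be the expectation of $\sum_{t\ge0}\gamma_i^t\,r_i(s_t,a_t,b_t)$ under $\mu$ when $s_0=s$. Let $W_i(s)$ be the best payoff that player~$i$ can obtain from $s$ by playing independently against the opponent's marginals. By the theory of discounted Markov decision processes~\cite{FV97}, these vectors are the unique solutions of
\begin{equation}\label{eq:bellman}
\begin{gathered}
 V_i(s)=\E_{(a,b)\sim\mu_s}Q_i^{V_i}(s,a,b),\\
 W_1(s)=\max_aQ_1^{W_1}(s,a,y_s),\qquad W_2(s)=\max_bQ_2^{W_2}(s,x_s,b).
\end{gathered}
\end{equation}

\begin{definition}[Stationary equilibria]
A policy is a \emph{coarse correlated equilibrium} (CCE) if $V_i(s)\ge W_i(s)$ for all $i$ and $s$. It is a \emph{Nash equilibrium} (NE) if, in addition, each $\mu_s$ is a product distribution. It is a \emph{correlated equilibrium} (CE) if each $\mu_s$ is a correlated equilibrium of the bimatrix game $(Q_1^{V_1}(s,\cdot,\cdot),Q_2^{V_2}(s,\cdot,\cdot))$.
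\end{definition}
This is the perfect stationary CCE of~\cite{DGZ23,FKPP26}. Every NE is a CE, and every CE is a CCE by monotonicity of the Bellman operator. The following standard description of Nash equilibria is immediate from~\eqref{eq:bellman}.

\begin{lemma}\label{lem:char}
A stationary profile $(x,y)$ is an NE if and only if there are $v_1,v_2\in\R^S$ such that, for all $s$,
\begin{align*}
 v_1(s)&\ge Q_1^{v_1}(s,a,y_s)\quad\text{for all }a,\text{ with equality on }\supp x_s,\\
 v_2(s)&\ge Q_2^{v_2}(s,x_s,b)\quad\text{for all }b,\text{ with equality on }\supp y_s.
\end{align*}
In that case $v_i=V_i=W_i$.
\end{lemma}

For a common discount factor, membership in $\FIXP$ is proved in~\cite{FRHH23}. We give an explicit map, based on the projection map of~\cite{EY10}, because Section~\ref{sec:switching} needs it. The Euclidean projection $\Pi$ onto a simplex is given by
\begin{equation}\label{eq:projection}
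 \Pi(w)_a=\max\{0,w_a-\vartheta\},\qquad
 \vartheta=\max_{k\ge1}\frac{(\text{sum of the $k$ largest entries of }w)-1}{k}.
\end{equation}
Let $K=(1+\max|r_i|)/(1-\max\gamma_i)$. For stationary profiles $(x,y)$ and $v_1,v_2\in[-K,K]^S$, define $F(x,y,v_1,v_2)=(x',y',v_1',v_2')$ by
\begin{equation}\label{eq:F}
 x_s'=\Pi\bigl(x_s+Q_1^{v_1}(s,\cdot,y_s)\bigr),\qquad v_1'(s)=\max_aQ_1^{v_1}(s,a,y_s),
\end{equation}
and symmetrically for player~2.

\begin{lemma}\label{lem:membership}
Every game with real data has an NE. For rational games, computing an NE, a CE, or a CCE is in $\FIXP$.
\end{lemma}
\begin{proof}
The map $F$ is a continuous self-map of a polytope. We have $x_s'=x_s$ exactly when $x_s$ is supported on maximizers of $Q_1^{v_1}(s,\cdot,y_s)$. So the fixed points are the tuples in Lemma~\ref{lem:char}. A sorting network evaluates~\eqref{eq:projection} by a circuit of polynomial size. To output a policy, add coordinates $\mu_s(a,b)\in[0,1]$ and map them to $x_s(a)y_s(b)$.
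\end{proof}

\section{Nonlinear Gates from Simultaneous Moves}\label{sec:framework}
\subsection{Pennies States}
A state is \emph{turn-based} if $|A_s|=1$ or $|B_s|=1$. It is a \emph{pennies state} with center $(\bar x,\bar y)\in[\frac13,\frac23]^2$ if both action sets contain $\{0,1\}$, $r_2=-r_1$ at $s$, and
\[
 r_1(s,a,b)=\begin{cases}
 (a-\bar x)(b-\bar y),&a,b\in\{0,1\},\\
 -1,&a\notin\{0,1\},\ b\in\{0,1\},\\
 1,&a\in\{0,1\},\ b\notin\{0,1\},\\
 0,&a,b\notin\{0,1\}.
 \end{cases}
\]
Its transitions are arbitrary. A game is \emph{regular} if each state is turn-based or a pennies state, all rewards lie in $[-1,1]$, and both discount factors are at most $1/100$.

The proof below adds the players' regrets, as in the argument that coarse correlated equilibria of zero-sum games have Nash marginals (see~\cite{CCDP16}). Here the weights in the sum depend on the state and on the policy.

\begin{lemma}[Forced mixing]\label{lem:mixing}
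In a regular game every CCE is an NE, and $\supp x_s=\supp y_s=\{0,1\}$ at every pennies state $s$.
\end{lemma}
\begin{proof}
Fix a CCE $\mu$ and write $Q_i=Q_i^{W_i}$. Since $|W_i|\le100/99$, we have $|Q_i-r_i|\le1/99$. Define
\[
 D_i(s)=V_i(s)-W_i(s)\ge0,\qquad D=\max_{i,s}D_i(s),\qquad \rho_i(s)=W_i(s)-\E_{\mu_s}Q_i(s,a,b).
\]
By~\eqref{eq:bellman}, $D_i(s)+\rho_i(s)$ is $\gamma_i$ times the expectation of $D_i$ at the next state. Hence
\begin{equation}\label{eq:gap}
 0\le D_i(s)+\rho_i(s)\le D/100 .
\end{equation}

Consider a pennies state $s$, and drop it from the notation. For $b\in[0,1]$, the affine function $Q_1(1,b)-Q_1(0,b)$ differs from $b-\bar y$ by at most $2/99$. The analogous statement holds for player~2. We may therefore write
\begin{equation}\label{eq:indifference}
 Q_1(1,b)-Q_1(0,b)=\kappa_1(b-\hat y),\qquad Q_2(a,1)-Q_2(a,0)=-\kappa_2(a-\hat x),
\end{equation}
where $|\kappa_i-1|\le4/99$ and $|\hat x-\bar x|,|\hat y-\bar y|\le2/95$. In particular $\hat x,\hat y\in(0,1)$. For all $(a,b)\in A_s\times B_s$ put
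\[
 G_1=Q_1(\hat x,b)-Q_1(a,b),\qquad G_2=Q_2(a,\hat y)-Q_2(a,b),\qquad Z=\frac{G_1}{\kappa_1}+\frac{G_2}{\kappa_2}.
\]
On $\{0,1\}^2$, equation~\eqref{eq:indifference} gives $-G_1/\kappa_1=G_2/\kappa_2=(a-\hat x)(b-\hat y)$, so $Z=0$.

Outside $\{0,1\}^2$ we claim that $Z>0$. The rewards are zero-sum, so
\[
 G_1+G_2\ge r_1(\hat x,b)-r_1(a,\hat y)-\tfrac4{99}.
\]
Each of the terms $r_1(\hat x,b)$ and $-r_1(a,\hat y)$ either equals $1$ or has absolute value at most $2/95$, and at least one equals $1$. Also $|G_i|\le200/99$ and $|1/\kappa_i-1|\le4/95$. Thus
\[
 Z\ge1-\tfrac2{95}-\tfrac4{99}-2\cdot\tfrac{200}{99}\cdot\tfrac4{95}>0 .
\]
The maxima in~\eqref{eq:bellman} give $\rho_i\ge\E_{\mu_s}G_i$, and therefore
\begin{equation}\label{eq:regret}
 \rho_1/\kappa_1+\rho_2/\kappa_2\ge\E_{\mu_s}Z\ge0 .
\end{equation}

At a turn-based state $\mu_s$ is a product, so $\rho_1,\rho_2\ge0$. Every state thus has weights $\lambda_1,\lambda_2\in[\frac12,2]$ with $\lambda_1\rho_1+\lambda_2\rho_2\ge0$. Sum~\eqref{eq:gap} with these weights at a state where $D$ is attained. This gives $D/2\le4D/100$. Hence $D=0$, and~\eqref{eq:gap} shows that all $\rho_i(s)$ vanish.

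Return to a pennies state. By~\eqref{eq:regret}, $\E Z=0$, so $\mu_s$ is supported on $\{0,1\}^2$. Since $\E G_i\le\rho_i=0$, both $\E G_i$ vanish. Thus the fully mixed action $\hat x$ is a best response to $y_s$, and~\eqref{eq:indifference} gives $y_s=\hat y$. Likewise $x_s=\hat x$. Finally, $\E G_1=0$ now says that the bits $a$ and $b$ are uncorrelated, so they are independent. Hence $\mu$ is an NE.
\end{proof}

At a pennies state, player~1 is therefore indifferent between $0$ and $1$. He obtains his equilibrium payoff by playing $\bar x$, which has expected reward zero. Consequently
\begin{equation}\label{eq:pennies-value}
 V_1(s)=\gamma_1\sum_{s'}P(s'\mid s,\bar x,y_s)\,V_1(s').
\end{equation}

\subsection{The Gate of a Transition Form}
\begin{definition}[Transition form]
A \emph{transition form} $\Phi$ consists of finite action sets $A,B$, a finite set $M$ of slots, and rational distributions $q(\cdot\mid a,b)\in\Delta(M)$. A state $s$ \emph{has form $\Phi$} if $A_s=A$, $B_s=B$, and there is a map $M\to S$ that sends each $q(\cdot\mid a,b)$ to $P(\cdot\mid s,a,b)$. The form is \emph{jointly controlled} if $q$ is neither a function of $a$ alone nor a function of $b$ alone.
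\end{definition}

\begin{lemma}\label{lem:block}
Let $\Phi$ be jointly controlled. There are a set $L\subseteq M$, two actions of each player labeled $0$ and $1$, and $\bar x,\bar y\in\{\frac13,\frac23\}$ such that $p(a,b)=q(L\mid a,b)$ satisfies
\begin{equation}\label{eq:block}
 p(a,b)=\pi+\alpha(a-\bar x)+\beta(b-\bar y)+\sigma(a-\bar x)(b-\bar y)\qquad(a,b\in[0,1])
\end{equation}
with rational coefficients, $\alpha\beta\ne0$, and $\sigma\ge0$.
\end{lemma}
\begin{proof}
The probability of some slot $\ell$ depends on $a$, and that of some slot $\ell'$ depends on $b$. If one of the two depends on both actions, let $L$ consist of that slot. Otherwise they are nonconstant functions of $a$ alone and of $b$ alone, and we take $L=\{\ell,\ell'\}$. In both cases the matrix $p$ has a nonconstant row $a_0$ and a nonconstant column $b_0$. Choose $a_1,b_1$ such that $p(a_1,b_0)$ and $p(a_0,b_1)$ both differ from $p(a_0,b_0)$.

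Label $b_0,b_1$ by $0,1$. Label $a_0,a_1$ by $0,1$ in an order that makes $\sigma=p(1,1)-p(1,0)-p(0,1)+p(0,0)$ nonnegative. For any center, \eqref{eq:block} holds with $\alpha=p(1,\bar y)-p(0,\bar y)$ and $\beta=p(\bar x,1)-p(\bar x,0)$. These affine functions of $\bar y$ and $\bar x$ are not identically zero, so each vanishes at no more than one of $\frac13,\frac23$.
\end{proof}

Fix $\Phi$, the data of Lemma~\ref{lem:block}, and a rational $\gamma_1\in(0,1/100]$. Define
\begin{equation}\label{eq:g}
 g(u)=\pi\gamma_1u-\frac{\alpha\beta\gamma_1^2u^2}{1+\sigma\gamma_1u}\qquad(u\in[0,1]).
\end{equation}
With $t=\gamma_1u$ we have $g(u)=t\,p(\bar x,y)$ for $y=\bar y-\alpha t/(1+\sigma t)$. Since $|\alpha|\le1$, this $y$ lies in $(0,1)$. Hence $0\le g(u)\le u/100$, and $g$ is a gate.

Let $\bot$ be an absorbing state with one action per player and zero rewards. A \emph{$g$-state with input $s'$} is a pennies state of form $\Phi$ and center $(\bar x,\bar y)$ whose slots in $L$ lead to $s'$ and whose other slots lead to $\bot$.

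\begin{lemma}[Payoff at a $g$-state]\label{lem:gstate}
Let $s$ be a $g$-state with input $s'$ in a regular game. In every NE, $V_1(s)=c\,V_1(s')$ for some $c\in[0,1/100]$. If $V_1(s')\in[0,1]$, then $V_1(s)=g(V_1(s'))$.
\end{lemma}
\begin{proof}
Put $t=\gamma_1V_1(s')$. Equation~\eqref{eq:pennies-value} gives $V_1(s)=t\,p(\bar x,y_s)$, which proves the first claim. For $a,b\in[0,1]$ we have $Q_1^{V_1}(s,a,b)=(a-\bar x)(b-\bar y)+t\,p(a,b)$. By Lemma~\ref{lem:mixing} player~1 is indifferent, so $(1+\sigma t)(y_s-\bar y)+\alpha t=0$. For $t\ge0$ this gives $y_s=\bar y-\alpha t/(1+\sigma t)$, and the second claim follows.
\end{proof}

\subsection{A Complete Gate Set}
\begin{lemma}\label{lem:basis}
The set $\{1,H,g\}$ simulates squaring and every affine gate. In particular, solving $\{1,H,g\}$-circuits is $\FIXP$-hard.
\end{lemma}
\begin{proof}
Affine gates are available by Lemma~\ref{lem:simulate}. Put $\tau=\sigma\gamma_1\ge0$. Since $\alpha\beta\ne0$, one affine gate applied to $u$ and $g(u)$ computes
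\[
 h(u)=\frac{\pi\gamma_1u-g(u)}{\alpha\beta\gamma_1^2}=\frac{u^2}{1+\tau u}\in[0,1].
\]
If $\tau=0$, this is $u^2$. Otherwise a second affine gate computes $1-\tau u+\tau^2h(u)=R_\tau(u)\in[0,1]$, and Lemma~\ref{lem:simulate} supplies squaring. Replacing each gate of Lemma~\ref{lem:source} by its simulation, which has constant size, is an SL-reduction.
\end{proof}

\section{Games with Joint Control}\label{sec:joint}
\subsection{Model}
The discount factors and the form $\Phi$ are fixed. The input lists the states, rewards, and transitions, and the output is a policy.

\begin{theorem}[Joint control]\label{thm:joint}
Fix rationals $\gamma_1,\gamma_2\in(0,1)$. Computing an NE, a CE, or a CCE is $\FIXP$-complete for each of the following classes:
\begin{enumerate}
\item[(a)] games in which each state is turn-based or has form $\Phi$, for any fixed jointly controlled $\Phi$;
\item[(b)] games with deterministic transitions and at most two actions per player at each state.
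\end{enumerate}
Hardness holds with rewards from a fixed finite set. Each class contains a rational game with no rational CCE.
\end{theorem}
Lemma~\ref{lem:membership} gives membership, so it remains to construct hard instances.

\subsection{Gate Construction}
Assume for now that $\gamma_1,\gamma_2\le1/100$; Lemma~\ref{lem:delay} removes this assumption. In case~(b), let $\Phi$ be the deterministic $2\times2$ form that selects one slot if $a=b=1$ and another slot otherwise. In both cases let $g$ be the gate~\eqref{eq:g} of $\Phi$.

We use \emph{averaging states} with two successors $s',s''$. In case~(a), such a state has one action per player and zero rewards, and moves to each successor with probability $\frac12$. In case~(b), it is a $2\times2$ pennies state with center $(\frac12,\frac12)$ that moves to $s'$ if $a=b$ and to $s''$ otherwise. This is a jointly controlled lottery~\cite{AM95}. In both cases, using~\eqref{eq:pennies-value} for the second, every NE of a regular game satisfies
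\begin{equation}\label{eq:average}
 V_1(s)=\tfrac{\gamma_1}2\bigl(V_1(s')+V_1(s'')\bigr).
\end{equation}

Let $\Gc$ be a $\{1,H,g\}$-circuit. The game $\Gamma_\Gc$ has the state $\bot$ and an \emph{output state} $o_k$ for each variable $z_k$.
\begin{itemize}
\item For $z_k=1$, the state $o_k$ has a single move, with rewards $(1,0)$, to $\bot$.
\item For $z_k=g(z_j)$, the state $o_k$ is a $g$-state with input $o_j$.
\item For $z_k=H(z_j,z_l)$, we add a \emph{test state} $c_k$ and three averaging states $m_k,m_k',m_k''$. Their successor pairs are $(m_k',m_k'')$, $(o_k,\bot)$, and $(o_j,o_l)$, respectively. The states $o_k$ and $c_k$ are turn-based and are given in Table~\ref{tab:H}.
\end{itemize}
The game $\Gamma_\Gc$ is regular and has at most five states per gate besides $\bot$.

\begin{table}[ht]
\centering
\begin{tabular}{cccccc}
\toprule
State & Player to move & Action & $r_1$ & $r_2$ & Next state\\
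\midrule
$o_k$ & 2 & withhold & $0$ & $0$ & $\bot$\\
 & & grant & $1$ & $\gamma_2/2$ & $c_k$\\
\midrule
$c_k$ & 1 & stop & $0$ & $0$ & $\bot$\\
 & & test & $-\gamma_1^3/2$ & $-1$ & $m_k$\\
\bottomrule
\end{tabular}
\caption{The output state and the test state of an $H$-gate.}
\label{tab:H}
\end{table}

\subsection{Correctness}
\begin{lemma}[Gate equations]\label{lem:sound}
In every CCE of $\Gamma_\Gc$, the payoffs $z_k=V_1(o_k)$ form a solution of $\Gc$. For each $H$-gate, $z_k$ equals the probability of granting at $o_k$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:mixing} the policy is an NE, so Lemma~\ref{lem:char} applies. Consider a gate $z_k=H(z_j,z_l)$. Let $\eta_k$ be the probability of granting at $o_k$, and let $\theta_k$ be the probability of testing at $c_k$. By~\eqref{eq:average}, testing is worth
\[
 d_k=\frac{\gamma_1^3}4\,(z_k+z_j+z_l-2)
\]
to player~1, and stopping is worth zero. Hence $V_1(c_k)=\max\{0,d_k\}$ and
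\begin{equation}\label{eq:output}
 z_k=\eta_k\bigl(1+\gamma_1\max\{0,d_k\}\bigr).
\end{equation}
For player~2, withholding is worth zero and granting is worth
\begin{equation}\label{eq:grant}
 \gamma_2\Bigl(\frac12-\theta_k\bigl(1-\gamma_2V_2(m_k)\bigr)\Bigr).
\end{equation}
Since $|\gamma_2V_2(m_k)|\le1/99$, this is positive for $\theta_k=0$ and negative for $\theta_k=1$. Thus
\begin{equation}\label{eq:signs}
 d_k>0\ \Rightarrow\ \theta_k=1\ \Rightarrow\ \eta_k=0,\qquad
 d_k<0\ \Rightarrow\ \theta_k=0\ \Rightarrow\ \eta_k=1 .
\end{equation}
The first chain and~\eqref{eq:output} give $z_k=\eta_k\in[0,1]$, whatever the values of $z_j$ and $z_l$.

Constant gates have $z_k=1$. From a $g$-gate, follow the inputs backwards. We reach either a gate of another type or a cycle of $g$-gates. On such a cycle all $z_k$ vanish, by the first claim of Lemma~\ref{lem:gstate}. The same claim, applied forwards, now shows that every $z_k$ lies in $[0,1]$. The second claim then shows that all $g$-gates are satisfied.

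Return to the $H$-gate. If $d_k>0$, then $z_k=0$ and $z_j+z_l>2$, which is impossible. So $z_k\le2-z_j-z_l$. If this inequality is strict, then $z_k=1$ by~\eqref{eq:signs}. Hence $z_k=H(z_j,z_l)$.
\end{proof}

Now let $\gamma_1,\gamma_2\in(0,1)$ be arbitrary fixed rationals. Choose an integer $T\ge2$ with $\gamma_1^T,\gamma_2^T\le1/100$, and define $g$ and $\Gamma_\Gc$ for the discount factors $\gamma_1^T,\gamma_2^T$. Subdivide each arc from a state to one of its successors by $T-1$ fresh \emph{delay states}, each with a single move and zero rewards. Let $\Gamma_\Gc'$ be the resulting game, with discount factors $\gamma_1,\gamma_2$. Every original state keeps its form, and the policies of the two games correspond one to one.

\begin{lemma}[Delay]\label{lem:delay}
The games $\Gamma_\Gc$ and $\Gamma_\Gc'$ have the same NEs and the same CCEs, with the same payoffs at the original states.
\end{lemma}
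\begin{proof}
Starting from an original state, play in $\Gamma_\Gc'$ is at original states exactly at times $0,T,2T,\dots$, and at these times it follows $\Gamma_\Gc$. So for each policy the two games have the same $V_i$ and $W_i$ at original states. At a delay state $n$ steps before the original state $s$, the difference $V_i-W_i$ equals $\gamma_i^n(V_i(s)-W_i(s))$. Delay states therefore impose no further condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:joint}]
Take a $\{1,H,g\}$-circuit. Add a constant gate $z_0=1$ and, for each original variable $z_k$, a gate $z_{k'}=H(z_0,z_k)$, so that $z_{k'}=1-z_k$ in every solution. Call the result $\Gc$. The game $\Gamma_\Gc'$ belongs to the required class and can be built in polynomial time. Its rewards come from a finite set that depends only on $\Phi,\gamma_1,\gamma_2$.

Let $\mu$ be any CCE of $\Gamma_\Gc'$. By Lemmas~\ref{lem:sound} and~\ref{lem:delay}, the numbers $z_k=1-\eta_{k'}$ solve the given circuit. Since $o_{k'}$ is turn-based, $\eta_{k'}$ is a single coordinate of $\mu$. This is an SL-reduction, and Lemma~\ref{lem:basis} gives $\FIXP$-hardness. Every NE and every CE is a CCE, so the reduction applies to all three notions.

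Finally, apply the construction to a circuit that simulates $z=1-z^2$. Every CCE of the resulting game has a coordinate equal to $1-z=(3-\sqrt5)/2$.
\end{proof}

\section{Games with Switching Control}\label{sec:switching}
\subsection{Model}
A game has \emph{switching control} if $S$ can be partitioned into $S_1$ and $S_2$ so that $P(\cdot\mid s,a,b)$ is independent of $b$ for $s\in S_1$ and independent of $a$ for $s\in S_2$.

\begin{theorem}[Switching control]\label{thm:switching}
If the rewards, transitions, and discount factors of a switching-control game lie in a subfield $\mathbb F\subseteq\R$, then the game has an NE with all probabilities and payoffs in $\mathbb F$. For rational games, computing a rational NE is in $\PPAD$, even if the discount factors are part of the input. It is $\PPAD$-hard for all fixed rational discount factors, already for turn-based games.
\end{theorem}

\subsection{Linear System Construction}
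Fix nonempty sets $A_s^+\subseteq A_s$ and $B_s^+\subseteq B_s$ for all states. Let $E_1$ be the following system in the unknowns $y$ and $v$:
\begin{equation}\label{eq:E}
 y_s\in\Delta(B_s^+),\qquad v(s)\ge Q_1^v(s,a,y_s)\ \text{ for all }a,\text{ with equality on }A_s^+\qquad(s\in S).
\end{equation}
Define $E_2$ symmetrically, with $x$ and a second payoff vector as unknowns. The systems share no unknown. By Lemma~\ref{lem:char}, any solution of $E_1$ together with any solution of $E_2$ gives an NE.

For $s\in S_1$ we have $Q_1^v(s,a,y_s)=r_1(s,a,y_s)+\gamma_1\sum_{s'}P(s'\mid s,a)v(s')$, so the conditions~\eqref{eq:E} at $s$ are linear in $(y_s,v)$. For $s\in S_2$, fix $a_s\in A_s^+$ and define
\begin{align*}
 Y_s&=\{y\in\Delta(B_s^+): r_1(s,a,y)\ge r_1(s,a',y)\text{ for all }a\in A_s^+,\ a'\in A_s\},\\
 f_s(y,v)&=Q_1^v(s,a_s,y).
\end{align*}
Here the continuation term of $Q_1^v(s,a,y)$ does not depend on $a$. Hence~\eqref{eq:E} holds at $s\in S_2$ if and only if
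\begin{equation}\label{eq:bilinear}
 y_s\in Y_s\quad\text{and}\quad v(s)=f_s(y_s,v).
\end{equation}

Suppose that we are given two vertices $y_s^-,y_s^+$ of the polytope $Y_s$ for each $s\in S_2$. Let $L_1$ be the system in $v$ and $(y_s)_{s\in S_1}$ that consists of~\eqref{eq:E} for $s\in S_1$ and
\begin{equation}\label{eq:interval}
 f_s(y_s^-,v)\le v(s)\le f_s(y_s^+,v)\qquad(s\in S_2).
\end{equation}
This is a system of linear inequalities. Define $L_2$ symmetrically.

\subsection{Correctness}
\begin{lemma}[Interpolation]\label{lem:interpolate}
Every solution of $L_1$ extends to a solution of $E_1$ by polynomially many field operations and comparisons. Conversely, every solution of $E_1$ restricts to a solution of $L_1$ for some choice of vertices. The same holds for $L_2$ and $E_2$.
\end{lemma}
\begin{proof}
Let $s\in S_2$. The function $f_s(\cdot,v)$ is linear. By~\eqref{eq:interval}, it takes the value $v(s)$ at a point $y_s$ of the segment from $y_s^-$ to $y_s^+$, which is found by solving one linear equation. This point satisfies~\eqref{eq:bilinear}, and $y_s$ occurs in no other condition of $E_1$. Conversely, given a solution of $E_1$, take vertices $y_s^-$ and $y_s^+$ that minimize and maximize $f_s(\cdot,v)$ over $Y_s$.
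\end{proof}

To compute suitable supports and vertices we round an approximate fixed point, following the treatment of piecewise-linear maps in~\cite{EY10}. We use two standard facts.
\begin{enumerate}
\item[(F1)] Consider a family of self-maps $F$ of rational polytopes that can be evaluated in polynomial time and have Lipschitz constants $2^{\mathrm{poly}(n)}$, where $n$ is the instance size. Given $\varepsilon>0$ in binary, finding a rational $\xi$ with $\|F(\xi)-\xi\|_\infty\le\varepsilon$ is in $\PPAD$~\cite[Proposition~2.2]{EY10}.
\item[(F2)] There is a polynomial $\psi$ with the following property. If a point satisfies a rational system of linear inequalities of encoding length $\ell$ within error $\varepsilon<2^{-\psi(\ell)}$, then the system has an exact solution within distance $2^{\psi(\ell)}\varepsilon$ of that point. Indeed, the least achievable error is the value of a linear program, so it has polynomial encoding length and must be zero. The distance bound then follows from~\cite[Theorem~10.5]{Sch86}.
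\end{enumerate}

\begin{lemma}[Rounding]\label{lem:round}
There is a polynomial $\chi$ such that the following holds for rational switching-control games of size $n$ and $\varepsilon=2^{-\chi(n)}$. From a rational point that the map $F$ of~\eqref{eq:F} moves by at most $\varepsilon$ in each coordinate, a rational NE of bit length $\mathrm{poly}(n)$ can be computed in polynomial time.
\end{lemma}
\begin{proof}
For all choices of supports and vertices, the systems that define $Y_s$ and $L_1$ have encoding length bounded by one polynomial in $n$. Write $O^*(\varepsilon)$ for a quantity bounded by $2^{\mathrm{poly}(n)}\varepsilon$, where the polynomial does not depend on $\chi$. We take $\chi$ large enough that (F2) applies to the errors of this form below.

Let $(x,y,v_1,v_2)$ be the given point, let $(x',y',v_1',v_2')$ be its image, and set $A_s^+=\supp x_s'$ and $B_s^+=\supp y_s'$. Fix $s$ and write $w_a=Q_1^{v_1}(s,a,y_s)$. By~\eqref{eq:projection}, there is $\vartheta$ such that $w_a-\vartheta\le x_s'(a)-x_s(a)$ for all $a$, with equality on $A_s^+$. So $w_a\le\vartheta+\varepsilon$ for all $a$, and $w_a\ge\vartheta-\varepsilon$ on $A_s^+$. Also $|v_1(s)-\max_aw_a|\le\varepsilon$. Replacing $y_s$ by $y_s'$ changes each $w_a$ by at most $|B_s|K\varepsilon$. Thus $(y',v_1)$ satisfies $E_1$ within error $O^*(\varepsilon)$, and $y_s'\in\Delta(B_s^+)$ holds exactly.

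Let $s\in S_2$. Subtracting the conditions for two actions cancels the continuation term, so $y_s'$ satisfies the inequalities of $Y_s$ within error $O^*(\varepsilon)$. By (F2), $Y_s$ contains a point $y_s''$ at distance $O^*(\varepsilon)$ from $y_s'$. Hence $|f_s(y_s'',v_1)-v_1(s)|=O^*(\varepsilon)$. By linear programming, find vertices $y_s^-,y_s^+$ that minimize and maximize $f_s(\cdot,v_1)$ over $Y_s$. Then
\[
 f_s(y_s^-,v_1)\le f_s(y_s'',v_1)\le f_s(y_s^+,v_1).
\]
So $v_1$ and $(y_s')_{s\in S_1}$ satisfy $L_1$ within error $O^*(\varepsilon)$, and $L_1$ is feasible by (F2). By symmetry, the same supports give a feasible system $L_2$. Solve both systems by linear programming and apply Lemma~\ref{lem:interpolate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:switching}]
Take a real NE and let $A_s^+,B_s^+$ be its supports. Then $E_1$ and $E_2$ are feasible, so by Lemma~\ref{lem:interpolate} some choice of vertices makes $L_1$ and $L_2$ feasible. The vertices have coordinates in $\mathbb F$ by Cramer's rule, so $L_1$ and $L_2$ have coefficients in $\mathbb F$. By Fourier--Motzkin elimination they have solutions in $\mathbb F$. Lemma~\ref{lem:interpolate} turns these into an NE over $\mathbb F$.

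The map $F$ is composed of bilinear maps on a bounded domain, maxima, and Euclidean projections, so it satisfies the hypotheses of (F1). With Lemma~\ref{lem:round}, this gives membership in $\PPAD$.

Hardness for discount factor $\frac12$ is due to~\cite{DGZ23}. For arbitrary fixed factors, take a circuit with gates $1-u$ and $\clip(u+v)$, rewrite it over $\{1,H\}$, and apply case~(a) of Section~\ref{sec:joint}. There are no $g$-gates, so the game is turn-based. A rational NE gives an exact solution of the circuit, and Lemma~\ref{lem:source} gives $\PPAD$-hardness.
\end{proof}

The games in the first case of Theorem~\ref{thm:dichotomy} have switching control and include all turn-based games. That case therefore follows from Theorem~\ref{thm:switching}. The second case follows from Lemma~\ref{lem:membership} and Theorem~\ref{thm:joint}(a).

\begin{remark}[Additive states]
Theorem~\ref{thm:switching} still holds if we also allow states whose rewards and transitions are sums of a function of $a$ and a function of $b$. At such a state, $Q_1^v(s,a,y)-Q_1^v(s,a',y)$ is affine in $v$ and independent of $y$. We put the comparisons between actions into $L_1$, take $Y_s=\Delta(B_s^+)$, and use~\eqref{eq:interval} as before. With unrestricted rewards, additive transitions are $\FIXP$-hard by Theorem~\ref{thm:joint}(a); they give the case $\sigma=0$ of~\eqref{eq:g}.
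\end{remark}

\section{Games with Zero-Sum Rewards}\label{sec:zero}
Players with different discount factors can trade payoffs across time~\cite{LP99}. We use this to replace an arbitrary pair of rewards by two successive zero-sum payments.

\begin{theorem}[Zero-sum rewards]\label{thm:zero}
If $\gamma_1\ne\gamma_2$, then Theorem~\ref{thm:joint} holds for games with $r_1+r_2=0$.
\end{theorem}
\begin{proof}
In $\Gamma_\Gc'$, the only moves whose rewards do not sum to zero are granting, testing, and the move of a constant gate. Each of them leads with probability one to a delay state that no other move enters. If such a move has rewards $(r,r')$, put
\[
 \omega'=\frac{r+r'}{\gamma_1-\gamma_2},\qquad \omega=r-\gamma_1\omega'.
\]
Give the move the rewards $(\omega,-\omega)$, and give the following delay state the rewards $(\omega',-\omega')$. The two steps are worth $\omega+\gamma_1\omega'=r$ to player~1 and $-\omega-\gamma_2\omega'=r'$ to player~2. Every play from an original state therefore keeps both of its payoffs. At a delay state, the new reward is added to both $V_i$ and $W_i$. So the NEs and CCEs are unchanged, and the proof of Theorem~\ref{thm:joint} applies.
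\end{proof}

\section*{AI disclosure}
This paper, including its proofs, was written by an AI model.

\appendix
\section{Equilibria with a Payoff Constraint}
We first show that the reduction loses no solution of the circuit.

\begin{lemma}\label{lem:onto}
For every solution $z$ of $\Gc$, the game $\Gamma_\Gc$ has an NE with $V_1(o_k)=z_k$ for all $k$.
\end{lemma}
\begin{proof}
Here $\gamma_1,\gamma_2\le1/100$ denote the discount factors of $\Gamma_\Gc$. For each $H$-gate define $d_k$ from $z$ as in Lemma~\ref{lem:sound}. Then $d_k\le0$, and $d_k<0$ implies $z_k=1$. Put $w_k=\gamma_2/2$ if $d_k<0$, and $w_k=0$ otherwise. Delete $c_k$, and give $o_k$ a single move to $\bot$ with rewards $(z_k,w_k)$.

The modified game is regular. Take an NE of it, with payoffs $v_1,v_2$. Then $v_1(o_k)=z_k$ for constant gates and $H$-gates. On a cycle of $g$-gates both sides vanish, and for the remaining $g$-gates equality follows inductively from Lemma~\ref{lem:gstate}.

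Now restore the original states. Keep the strategies at unmodified states and all payoffs defined so far. Let player~2 grant with probability $z_k$. Let player~1 test with probability $\theta_k=0$ if $d_k<0$, and $\theta_k=1/(2-2\gamma_2v_2(m_k))\in(0,1)$ if $d_k=0$. Set $v_1(c_k)=0$ and $v_2(c_k)=-\theta_k(1-\gamma_2v_2(m_k))$.

At $c_k$, testing is worth $d_k\le0$ and is used only if $d_k=0$. At $o_k$, player~1 receives $z_k$, and by~\eqref{eq:grant} granting is worth $w_k$ to player~2. She grants with certainty if $w_k>0$ and is indifferent otherwise. The conditions of Lemma~\ref{lem:char} thus hold at $o_k$ and $c_k$. At all other states they are unchanged.
\end{proof}

\begin{corollary}\label{cor:etr}
Consider the problem of deciding, for a game, a state $s$, and a rational $c$, whether some NE has $V_1(s)\ge c$. It is $\exists\R$-complete for each class in Theorem~\ref{thm:joint}, and it is in $\mathrm{NP}$ for switching-control games.
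\end{corollary}
\begin{proof}
Lemma~\ref{lem:char} gives membership in $\exists\R$. For switching control, guess the supports and vertices, add $v(s)\ge c$ to $L_1$, and test $L_1$ and $L_2$ for feasibility. This is correct by Lemma~\ref{lem:interpolate}.

Deciding whether a system of equations $\xi=1$, $\xi+\xi'=\xi''$, and $\xi\xi'=1$ has a solution with all variables in $[\frac12,2]$ is $\exists\R$-complete~\cite{AAM22}. For each variable $\xi$, introduce a gate $u=\clip(u)$, which leaves $u$ free, and let $w=(1+3u)/4$ represent $\xi/2$. The three kinds of equation become
\[
 w=\frac12,\qquad \frac{w+w'}2=\frac{w''}2,\qquad \Bigl(\frac{w+w'}2\Bigr)^2=\frac{w^2+w'^2}4+\frac18 .
\]
Affine and squaring gates compute each side exactly. For each equation $f=f'$, compute $\clip(f-f')$ and $\clip(f'-f)$. Let $z_*$ be one minus the clipped sum of all these values. The system is solvable exactly when the circuit has a solution with $z_*=1$. Rewrite the circuit over $\{1,H,g\}$ by Lemma~\ref{lem:basis}, and call it $\Gc$. By Lemmas~\ref{lem:sound}, \ref{lem:delay}, and~\ref{lem:onto}, such a solution exists exactly when $\Gamma_\Gc'$ has an NE with $V_1(o_*)\ge1$.
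\end{proof}

\end{document}
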